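\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{Classification of the global solutions of the parabolic-parabolic Keller-Segel model with degradation in $\R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large time behaviour of all global solutions of the planar parabolic-parabolic Keller-Segel system with chemical degradation. The mass is arbitrary, and neither symmetry nor boundedness is assumed. Either the cell density spreads like the heat kernel, or exactly one aggregate of mass $8\pi$ forms in infinite time at a fixed point, while the remaining mass spreads. In the second case the aggregate has a universal profile and size, outside a set of times of density zero. The proof combines the energy method, a quantitative analysis of the Liouville equation and an equation of motion for the aggregates.
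\end{abstract}

\paragraph{keywords.} Chemotaxis, parabolic system, infinite time blow-up, mass quantization, energy method, Liouville equation.

\section{Introduction}

A population of cells which follows the gradient of a chemical that it secretes undergoes two opposite effects: random motion spreads it, and the signal gathers it. The simplest description of this competition is due to Patlak \cite{Pa} and to Keller and Segel \cite{KS}. In the non-dimensional variables of \cite{CC} it reads
\begin{equation}\label{KS}
\left\{\begin{array}{rcl}
\partial_tn&=&\Delta n-\nabla\cdot(n\nabla c),\\
\e\partial_tc&=&\Delta c+n-\alpha c,
\end{array}\right.\qquad t>0,\ x\in\R^2,\qquad (n,c)|_{t=0}=(n_0,c_0).
\end{equation}
Here $n$ is the cell density, $c$ the chemical concentration, $\e>0$ a relaxation time and $\alpha\ge0$ the degradation rate. The mass $M=\int n_0$ is conserved.

The value $M=8\pi$ is critical. Calvez and Corrias \cite{CC} obtained global solutions for $M<8\pi$ from the free energy and the Onofri inequality. The case $M=8\pi$ was treated by Mizoguchi \cite{Mi1} and Hosono \cite{Ho1}. Above $8\pi$, some radial solutions blow up in finite time \cite{HV,Mi2}. The energy approach to blow-up rests on inequalities between the energy and its dissipation, which were obtained for radial functions \cite{Wi,MLL}.

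Much less is known about the behaviour of the global solutions. When $\alpha=0$ there are self-similar solutions, whose mass may exceed $8\pi$ if $\e$ is large \cite{BCD}. When $\alpha>0$, convergence to the heat kernel was studied in \cite{NSU} for solutions assumed to be bounded. Boundedness is itself delicate: see \cite{Ho2} for radial solutions of subcritical mass. In bounded domains, unbounded non-radial solutions were found in \cite{HW}, without deciding between finite and infinite time. The parabolic-elliptic system ($\e=0$) is better understood. We mention infinite time aggregation at the critical mass \cite{BCM,BC1}, its quantization in bounded domains \cite{SS}, and the classification of radial dynamics in the plane \cite{BC2}.

Our aim is to describe every global solution of \eqref{KS} with $\alpha>0$. We write
\[
G_t=\frac{e^{-|x|^2/4t}}{4\pi t},\qquad U_{\lambda,\xi}=\frac{8\lambda^2}{(\lambda^2+|x-\xi|^2)^2},\qquad V_{\lambda,\xi}=-2\log(\lambda^2+|x-\xi|^2).
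\]
The \emph{bubble} $U_{\lambda,\xi}=-\Delta V_{\lambda,\xi}$ has mass $8\pi$. The main results are as follows.

\begin{thm}[Classification]\label{main}
Let $\e>0$, $\alpha>0$, and let $(n_0,c_0)$ be non-negative, with
\begin{description}
\item[(H1)] $n_0\in L^1\cap L^\infty(\R^2)$, $M>0$ and $\int|x|^2n_0<\infty$;
\item[(H2)] $c_0\in L^1\cap H^1\cap W^{1,\infty}(\R^2)$.
\end{description}
If the solution of \eqref{KS} is global, then exactly one of the following holds as $t\to\infty$.
\begin{description}
\item[(i)] $\|n(t)-MG_t\|_1=O(t^{-1/20})$ and $\|n(t)\|_\infty\to0$.
\item[(ii)] $M>8\pi$, and there is a point $\xi_\infty$ such that
\[
\Big|\int_{|x-\xi_\infty|<t^{-1/20}}n(t)-8\pi\Big|+\int_{|x-\xi_\infty|>t^{-1/20}}\big|n(t)-(M-8\pi)G_t\big|=O(t^{-1/20}).
\]
\end{description}
\end{thm}

\begin{thm}[Profile of the aggregate]\label{profile}
In case (ii) there are a curve $z(t)\to\xi_\infty$ and a set of times $\mathcal S$, with $|\mathcal S\cap[0,T]|=O(T^{1/2})$, such that for $t\notin\mathcal S$
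\[
\big\|n(t)-(M-8\pi)G_t-U_{\bar\lambda(t),z(t)}\big\|_1=O(t^{-1/20}),\qquad \bar\lambda(t)^2=\frac{e^{-4\gamma}(M-8\pi)}{2\pi\alpha^2\,t},
\]
where $\gamma$ is Euler's constant.
\end{thm}

Thus, however large the mass, two aggregates cannot persist forever, and the whole population cannot aggregate in infinite time. Let us also say what is not proved. The theorems classify the global solutions, but we do not construct data for which (ii) occurs. Theorem \ref{main} holds at all large times, whereas the profile is obtained only outside $\mathcal S$. No attempt is made to optimize the exponent $1/20$.

The first difficulty is proper to $\e>0$. A bubble of size $\lambda$ has to drag its chemical field, so its mobility is of order $1/|\log\lambda|$. Two very small bubbles might therefore stay close together while dissipating almost no energy. We exclude this by showing that a very small bubble absorbs surrounding cells and becomes supercritical. At times of small dissipation the solution then splits into $k$ bubbles and a diffuse part, and the free energy determines $k$. Finally, the bubbles have to move far apart, while their centres obey an attractive differential system up to integrable errors. This forces $k\le1$.

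Several ingredients are borrowed. Closing a differential inequality between energy and dissipation is the method of \cite{Wi}. Lemma \ref{bubble} is a perturbative form of the classical integration of the Liouville equation through the Schwarzian derivative, and its conclusion is modelled on the estimate of Li \cite{Li}. The positivity estimates adapt the methods of De Giorgi and Moser \cite{Mo}. The use of modulated centres and scales follows the blow-up literature, for instance \cite{RS}.

Section \ref{S2} collects the properties of the free energy. Sections \ref{S3} and \ref{S4} contain the \emph{a priori} estimates. Section \ref{S5} describes the solution when the dissipation is small. Section \ref{S6} gives the large time behaviour with $k$ bubbles, and Section \ref{S7} shows that $k\le1$. Three technical lemmas are proved in the Appendix.

Constants, including those in $\lesssim$ and $O(\cdot)$, may depend on $\e$, on the data and on auxiliary exponents. We write $B_r(x)$ for balls and $\langle\cdot\rangle_B$ for the mean over $B$. We fix a smooth non-increasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

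\section{The free energy and the control of the second moment}\label{S2}

By scaling we take $\alpha=1$. Under (H1)--(H2) the local theory is standard (see \cite{Mi1,Ho1}). For $t>0$ the solution is smooth and positive, $c(t)\in H^2$, and the norms in (H1)--(H2) are locally bounded in time. From now on the solution is global and $t\ge1$. Put
\[
\omega=ne^{-c},\qquad J=n\nabla c-\nabla n,\qquad u=J/n=-\nabla\log\omega,\qquad f=\e\partial_tc+c,
\]
so that $\partial_tn=-\nabla\cdot J$ and $\Delta c=f-n$. The free energy and its dissipation,
\[
\E=\int n\log n-\int nc+\frac12\|c\|_{H^1}^2,\qquad D=\int n|u|^2+\e\|\partial_tc\|_2^2,
\]
satisfy $\E'=-D$ \cite[Proposition 2.1]{CC}. We shall also use
\[
\ell=1+\|\nabla c\|_2^2,\qquad I=\int|x|^2n,\qquad \N(t)=1+\log t+\int_1^tD,\qquad \mathcal L=\E+\frac I{4t}.
\]
With $v=x/2t$, differentiation gives
\begin{equation}\label{Lprime}
\mathcal L'=-\e\|\partial_tc\|_2^2-\int n\,(|u|^2-u\cdot v+|v|^2)\le-D/2 .
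\end{equation}
For a Lipschitz function $\varphi$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{transport}
\Big|\frac d{dt}\int n\varphi\Big|\le\Lip(\varphi)\sqrt{MD},\qquad \Big|\frac d{dt}\Big(\int n\varphi^2\Big)^{1/2}\Big|\le\Lip(\varphi)\sqrt D .
\end{equation}
In particular $I\lesssim t\N$. Duhamel's formula for $c$ and mass conservation give, for $1\le q<\infty$, $R\le1/2$ and every ball $B_r$,
\begin{equation}\label{duh}
\|c\|_q\lesssim1,\qquad \langle c\rangle_{B_R}+\|e^{R^2\Delta}c\|_\infty\lesssim\log(1/R),\qquad\|\nabla c\|_{L^{4/3}(B_r)}\lesssim r^{1/2}.
\end{equation}
The last bound follows from $\|\nabla e^{s\Delta}n\|_{L^{4/3}(B_r)}\lesssim\min(s^{-3/4},r^{3/2}s^{-3/2})$. Hence $\|f\|_2\lesssim1+\sqrt D$. Testing the equation for $c$ against $c$, we also get
\begin{equation}\label{ellc}
\ell\lesssim1+\|c\|_\infty+\sqrt D .
\end{equation}

Let $\B$ be the Bessel kernel, that is, the kernel of $(1-\Delta)^{-1}$, and let $a_0=4(\log2-\gamma)$. The function $\B$ is radially decreasing, and near the origin
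\[
8\pi\B(x)=a_0-4\log|x|+O(|x|^2|\log|x||),\qquad x\cdot\nabla\B(x)=-\tfrac1{2\pi}+O(|x|^2|\log|x||).
\]
At infinity $\B$ and $|\nabla\B|$ are comparable to $|x|^{-1/2}e^{-|x|}$, and all derivatives are $O(e^{-|x|})$. We have
\begin{equation}\label{h}
c=\B*n-h,\qquad h=\e\B*\partial_tc,\qquad \|h\|_{H^2}\lesssim\|\partial_tc\|_2,
\end{equation}
and, by completing the square,
\begin{equation}\label{Esplit}
\E=\int n\log n-\frac12\int n\,\B*n+\frac12\|h\|_{H^1}^2 .
\end{equation}
Finally, for a Lipschitz vector field $X$,
\begin{equation}\label{virial}
\int J\cdot X+\int nX\cdot\nabla h=\int n\,\nabla\cdot X+\frac12\iint(X(x)-X(y))\cdot\nabla\B(x-y)\,n(x)n(y).
\end{equation}

\section{\emph{A priori} estimates from the Liouville equation}\label{S3}

Set $K=\sqrt{(1+D)\ell}$. Below the scale $1/K$, every high peak of $c$ is a single bubble. The proof is given in Appendix \ref{A1}.

\begin{lem}[Bubble lemma]\label{bubble}
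There are $\kappa\in(0,\frac12)$ and $C_0$ with the following property. Suppose that at some time $0<R\le\kappa/K$ and $c(y)\ge C_0\log(1/R)$. Then there are $a$, $\lambda\in(0,R/8]$ and $\xi\in B_{R/8}(y)$ such that $c=a+V_{\lambda,\xi}+e$ on $B_R(\xi)$, with
\begin{gather*}
4\log R-C\le a\le C\log(1/R),\qquad\log(R/\lambda)\lesssim\ell,\qquad|e|\lesssim K(\lambda+|x-\xi|),\\
\|\nabla e\|_{L^{50}(B_R(\xi))}+\|n-U_{\lambda,\xi}\|_{L^{3/2}(B_R(\xi))}\lesssim K .
\end{gather*}
\end{lem}

\begin{lem}\label{lower}
For every mass, $\N(t)\lesssim\log t+\log(1+D(t)+\ell(t))$.
\end{lem}
\begin{proof}
Take $R=\kappa/K$ and $c_R=e^{R^2\Delta}c$. By Plancherel's formula, $\|c-c_R\|_2\le R\|\nabla c\|_2$ and
\[
\|\nabla c\|_2^2\ge\int\nabla c\cdot\nabla(c-c_R)=\int(n-f)(c-c_R)\ge\int nc-C\log(1/R).
\]
Therefore, by Jensen's inequality,
\[
\mathcal L\ge\int n\Big(\log n-\frac c2+\frac{|x|^2}{4t}\Big)-C\log\frac1R\ge-M\log\int e^{c/2-|x|^2/4t}-C\log\frac1R .
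\]
On a ball of radius $R/4$, either $c<C_0\log(1/R)$ everywhere, or the ball lies in a ball $B_R(\xi)$ given by Lemma \ref{bubble}. In both cases the mean of $e^{c/2}$ is $O(R^{-C}\ell)$. Hence $\mathcal L\ge-M\log t-C\log(1+D+\ell)$. We conclude with \eqref{Lprime}.
\end{proof}

\section{\emph{A priori} estimates from positivity}\label{S4}

To use Lemma \ref{lower} we must control $\ell$. We start from two lower bounds on $n$, proved in Appendix \ref{A2}.

\begin{lem}\label{logest}
Let $\eta>0$, $t_1\ge2$, $0<r_0\le1/2$ and $x_0\in\R^2$. For $t_1-r_0^2\le t\le t_1$,
\[
\big\langle(\log n(t))_-\big\rangle_{B_{r_0}(x_0)}\lesssim t_1^\eta\big(\N(t_1)+\log(1/r_0)+|x_0|^2/t_1\big)^2 .
\]
\end{lem}

\begin{lem}\label{DG}
For every $N$ there is $\theta>0$ with the following property. Let $Q=B_r(x_0)\times(t_1-r^2,t_1)$, with $t_1-r^2\ge1$. If $\iint_Qf^2\le\theta$ and $|\{n<\delta\}\cap Q|\le\theta r^4$, then
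\[
|\{x\in B_{r/2}(x_0):n(x,t_1)<s\delta\}|\lesssim s^Nr^2\qquad(0<s<1).
\]
\end{lem}

\begin{prop}[There are no very small bubbles]\label{noreturn}
Let $\eta>0$, $t_1\ge2$ and $H\ge2$. Assume that $D(t_1)+\ell(t_1)\le H$, and that $\int_{t_1-s}^{t_1+s}(D+\ell)\le Hs$ for $0<s\le1/H$. Then
\[
\|c(t_1)\|_\infty\lesssim t_1^\eta(\N(t_1)+\log H)^2 .
\]
\end{prop}
\begin{proof}
Choose large constants $N_1,N_2,C_1$, in this order. We may assume that $H$ is large in terms of $N_1$ and $N_2$. Put
\[
A=\exp\big(C_1t_1^\eta(\N(t_1)+\log H)^2\big),\quad A_1=A^{N_1},\quad R=A_1^{-2},\quad\rho=A_1^{-N_2},\quad r_1=\rho^{5/4}.
\]
In this proof the exponents in $A^C$ and $A_1^C$ are absolute, and all other constants are absorbed in $A$. On $\mathcal I=[t_1,t_1+A\rho^2]$, the integrals of $D+\ell$ and of $\sqrt D$ are at most $A^2\rho^2$. Call $t\in\mathcal I$ \emph{regular} if $D+\ell\le A_1$. Then $K\le A_1$ at regular times, and
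\begin{equation}\label{irr}
\int_{\text{irregular}}(1+\sqrt D)\,dt\le2A^2A_1^{-1/2}\rho^2 .
\end{equation}
Suppose that $\|c(t_1)\|_\infty\ge C_2\log A$ with $C_2$ large. Lemma \ref{bubble}, applied at a maximum point, gives parameters $(a_1,\lambda_1,x_0)$ with $\lambda_1\le\rho^8$. We shall reach a contradiction.

\smallskip\emph{First step: the time $t_1$.} The ball $B_1(x_0)$ has mass at least $1$, so $|x_0|^2\lesssim t_1\N(t_1)$. Apply Lemmas \ref{logest} and \ref{DG} with radius $1/H$, $N=5N_1N_2$ and $s=\delta=A^{-1/2}$. Their hypotheses hold because $H$ and $C_1$ are large. Taking $x_0$ as the origin from now on, we obtain
\begin{equation}\label{pos}
n(t_1)\ge1/A\quad\text{on }B_\rho,\text{ except on a set of measure }\rho^2/10 .
\end{equation}
Let $g=\sqrt\omega$, so that $D\ge4\int e^c|\nabla g|^2$. For $\lambda_1\le|x|\le R$, the weight $e^c$ is comparable to $e^{a_1}|x|^{-4}$. For $\lambda_1\le s\le2\lambda_1\le r\le R$ we have, in polar coordinates,
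\[
g(r,\theta)^2\le2g(s,\theta)^2+r^4\int_s^r|\partial_\tau g(\tau,\theta)|^2\tau^{-3}d\tau .
\]
Multiply by $e^{a_1}r^{-4}$, integrate in $\theta$ and average in $s$. This gives $\int n(r,\theta)\,d\theta\lesssim\lambda_1^2r^{-4}+A$. Together with Lemma \ref{bubble}, it shows that at time $t_1$
\begin{equation}\label{t1}
\int_{B_{\rho^6}}n=8\pi+O(A^C\rho^4),\qquad\int_{B_{8\rho}\setminus B_{\rho^6}}n\le A^C\rho^2,\qquad\int_{B_{8\rho}}|x|^2n\le A^C\rho^4 .
\end{equation}

\emph{Second step: all times in $\mathcal I$.} Let $\chi_0=\chi(|x|/r_1)$ and $\mathcal O=B_{4\rho}\setminus B_{r_1/2}$. By \eqref{transport} and \eqref{t1},
\begin{equation}\label{allt}
\int_{B_{4\rho}}|x|^2n\le A^C\rho^4,\qquad\int_{\mathcal O}n\le A^C\rho^{3/2},\qquad\int n\chi_0=8\pi+O(A^C\rho^{3/4}).
\end{equation}
Moreover $\|c(t)-c(t_1)\|_2\le A^C\rho^2$. Define $\xi(t)$ and $\mu(t)>0$ by
\[
\int n(x-\xi)\chi_0=0,\qquad4\pi^2\mu=\int n|x-\xi|\chi_0 .
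\]
Then $|\xi|+\mu\le A^C\rho^2$ and $|\xi'|+|\mu'|\lesssim\sqrt D$. Put
\[
\chi_\xi=\chi(|x-\xi|/r_1),\qquad Z_{\mu,\xi}=4+(x-\xi)\cdot\nabla V_{\mu,\xi}=\frac{4\mu^2}{\mu^2+|x-\xi|^2},\qquad q=Z_{\mu,\xi}\chi_\xi,
\]
and $\tilde c=c-a_1-V_{\mu,\xi}$. The $L^2$ norms of $\partial_\mu V_{\mu,\xi}$, $\partial_\mu Z_{\mu,\xi}$ and $\nabla Z_{\mu,\xi}$ do not depend on $\mu$. A translation by a small vector $d$ changes $V_{\mu,\xi}$ by $O(|d|\,|\log|d||^{1/2})$ in $L^2(B_1)$. Therefore
\begin{equation}\label{crude}
\|q\|_2+\|\tilde c\|_{L^2(B_{3r_1})}\le A^C\rho^2,\qquad\|\partial_tq\|_2\lesssim\sqrt D .
\end{equation}

\emph{Third step: regular times.} The mean of $c(t)$ on $B_\rho$ is at least $4\log(R/\rho)-C$. This exceeds $C_0\log(1/R)$ when $N_2$ is large. So Lemma \ref{bubble} gives $c=a+V_{\lambda,\xi_*}+e$ on a ball containing $B_{8\rho}$, and $\|\nabla e\|_{L^2(B_{3r_1})}\le A_1^C\rho^{6/5}$. Since $n-U_{\lambda,\xi_*}=f-\Delta e$, every Lipschitz function $\varphi$ supported in $B_{2r_1}$ satisfies
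\[
\Big|\int(n-U_{\lambda,\xi_*})\varphi\Big|\le A_1^C\rho^{49/20}\Lip(\varphi).
\]
The choices $\varphi=\chi_0$ and $\varphi=|x|\chi_0$ give $\lambda+|\xi_*|\le A_1^C\rho^2$. Next take $\varphi=(x-\xi)\chi_0$ and $\varphi=|x-\xi|\chi_0$. Since $\int|x|U_{\lambda,0}=4\pi^2\lambda$, we obtain
\begin{equation}\label{param}
|\xi-\xi_*|+|\mu-\lambda|\le A_1^C\rho^{49/20}.
\end{equation}
Comparing the means of $c(t)$ and $c(t_1)$ on $B_{2\rho}\setminus B_\rho$ gives $|a-a_1|\le A_1^C\rho$. With $Z=4+(x-\xi)\cdot\nabla c$, it follows that
\begin{equation}\label{fine}
\|\tilde c\|_{L^2(B_{3r_1})}\le A_1^C\rho^{9/4},\qquad\|Z\chi_\xi-q\|_2\le A_1^C\rho^{49/20}.
\end{equation}
Let $\partial_\theta$ denote the angular derivative about $\xi$. On $\mathcal O$ we have $|Z|+|\partial_\theta c|\le A_1^C\rho^{6/5}+|x-\xi||\nabla e|$. Also $\|n\|_{L^{3/2}(\mathcal O)}\le A_1^C$, so interpolation with \eqref{allt} gives $\|n\|_{L^{50/49}(\mathcal O)}\le A_1^C\rho^{7/5}$. Hence
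\begin{equation}\label{outer}
\int_{\mathcal O}n|Z|+r_1^{-2}\int_{\mathcal O\cap B_{3r_1}}\big(Z^2+(\partial_\theta c)^2\big)\le A_1^C\rho^{12/5}.
\end{equation}

\emph{Fourth step: a virial inequality.} Let $\Phi(\sigma)=1-\sigma$ for $\sigma\le\frac12$, and $\Phi(\sigma)=\frac12(\frac32-\sigma)_+^2$ for $\sigma\ge\frac12$. Then $\sigma\Phi''-\Phi'\ge\Phi$. Put $\sigma=|x-\xi|^2/\rho^2$ and $\Psi=\int n\Phi(\sigma)$. The equation for $n$ gives
\[
\rho^2\Psi'=4\int n(\sigma\Phi''-\Phi')+2\int n\Phi'Z-2\xi'\cdot\int n\Phi'(x-\xi).
\]
The functions $\Phi'+\chi_0$ and $\Phi'+\chi_\xi$ are supported in $\mathcal O$. By the definition of $\xi$, the last integral is therefore $O(A^C\rho^{5/2})$. With $r=|x-\xi|$, an integration by parts gives the Pohozaev identity
\[
\int(n-f)Z\chi_\xi=-\int Z\chi_\xi\,\Delta c=16\pi+\frac12\int\frac{\partial_r\chi_\xi}r\big(Z^2-(\partial_\theta c)^2\big).
\]
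We use \eqref{fine}, \eqref{outer} and the bound $\|c\|_{L^2(B_{3r_1})}\le\rho$, which follows from \eqref{duh}. At regular times they yield
\begin{equation}\label{Psi}
\rho^2\Psi'\ge4(\Psi-8\pi)-2\e\int q\,\partial_tc-A_1^C\rho^{12/5}.
\end{equation}
The term containing $\partial_tc$ is almost a time derivative. Indeed, by radial symmetry about $\xi$,
\[
\int q\,\partial_tV_{\mu,\xi}=-16\pi\mu\mu'\big(1+O(\mu^2/r_1^2)\big).
\]
So the function
\[
Y=\Psi-8\pi+\frac{2\e}{\rho^2}\Big(\int\tilde c\,q-8\pi\mu^2\Big)
\]
satisfies
\[
\rho^2Y'=\rho^2\Psi'+2\e\int q\,\partial_tc+2\e\int\tilde c\,\partial_tq+O(\mu^3|\mu'|r_1^{-2}).
\]
At regular times, \eqref{fine} gives $\Psi-8\pi\ge Y-A_1^C\rho^{9/4}$, and then \eqref{Psi} gives
\[
Y'\ge4\rho^{-2}Y-A_1^C\rho^{1/4}.
\]
At all times, \eqref{allt} and \eqref{crude} give $|Y'|\le A^C\sqrt D$.

The time $t_1$ is regular, and $|\xi(t_1)|+\mu(t_1)\le A_1^C\rho^{49/20}$ by \eqref{param}. So \eqref{pos}, \eqref{t1} and \eqref{fine} give $A^{-2}\rho^2\le Y(t_1)\le A^C\rho^2$. In particular $|Y|\le A^C\rho^2$ on $\mathcal I$. Integrate the derivative of $e^{-4(t-t_1)/\rho^2}Y$ over $\mathcal I$, using \eqref{irr} at the irregular times. We find
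\[
e^{-4A}A^C\rho^2\ge\big(A^{-2}-A_1^C\rho^{1/4}-A^CA_1^{-1/2}\big)\rho^2\ge\tfrac12A^{-2}\rho^2 .
\]
This is impossible for large $A$.
\end{proof}

\begin{thm}[\emph{A priori} estimates]\label{apriori}
Every global solution satisfies the following.
\begin{description}
\item[(i)] $\N(t)\lesssim\log t$ and $I(t)\lesssim t\log t$ for $t\ge2$.
\item[(ii)] For every $\eta>0$ and every $N$, the set $\Z=\{t:\ell(t)>t^\eta+D(t)\}$ satisfies
\[
\int_{\Z\cap[T,2T]}(1+\ell-D)\,dt=O(T^{-N}).
\]
\end{description}
\end{thm}
\begin{proof}
Let $T\ge3$ and $X=\int_1^T\ell$. Let $\mathcal M$ be the Hardy-Littlewood maximal function of $(D+\ell)\mathbf 1_{[1,T]}$. Proposition \ref{noreturn} applies at almost every $t\in(2,T)$ with $H=2+(T-t)^{-1}+2\mathcal M(t)$. By \eqref{ellc} and the maximal inequality,
\begin{equation}\label{ellH}
\ell-D\lesssim T^\eta(\N(T)+\log H)^2,\qquad|\{H>s\}|\lesssim(\N(T)+X)/s\quad(s\ge4).
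\end{equation}
Taking $\eta=1$ and integrating, we get $X\lesssim T^2(\N(T)^2+\log^2(2+X))$. Hence $X\lesssim T^3\N(T)^2$.

Now exponentiate Lemma \ref{lower} and integrate in time. For $T\le T'<T''\le T+1$ this gives
\[
(T''-T')\,e^{\N(T')/C}\le CT^C\N(T'')^2 .
\]
If $\N(T)/\log T$ were larger than a suitable constant, induction would give $\N(T+1-2^{-j})\ge2^j\N(T)$ for all $j$. This contradicts $\N(T+1)<\infty$, and (i) follows.

For (ii), use \eqref{ellH} with $4T$ and $\eta/2$ in place of $T$ and $\eta$. For large $T$ and $s\ge T^\eta$, the set $\{t\in[T,2T]:\ell-D>s\}$ then has measure $O(T^4\exp(-s^{1/4}/C))$. Integration in $s$ gives (ii).
\end{proof}

\section{The solution at times of small dissipation}\label{S5}

In this section the time is fixed, and $\delta$, $\Lambda$ are numbers such that
\begin{equation}\label{quiet}
D\le\delta^2,\qquad C_*+\ell+\log(1/\delta)\le\Lambda\le\delta^{-1/C_*},
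\end{equation}
where $C_*$ is a large constant. We write $X=O_*(Y)$ when $|X|\le\Lambda^CY$, with $C$ depending only on $\e$ and the data. We set $R=\Lambda^{-2}$ and $g=\sqrt\omega$.

\begin{lem}[Decomposition]\label{dec}
There are $k\ge0$ points $\xi_i$ and scales $\lambda_i=O_*(\delta)$, with $\log(1/\lambda_i)\lesssim\Lambda$, for which the following holds. Let $n_i$ be the restriction of $n$ to the \emph{core} $B_{R/6}(\xi_i)$, and let $n_o=n-\sum n_i$ and $U_i=U_{\lambda_i,\xi_i}$. Let $\chi_i$ be a cutoff equal to $1$ on $B_{R/5}(\xi_i)$ and supported in $B_{R/4}(\xi_i)$, with $\Lip(\chi_i)\lesssim1/R$.
\begin{description}
\item[(a)] $n_o=O_*(\omega)$ and $\|\omega\|_2\lesssim\delta$. On every unit ball, $\|\omega\|_{L^2(B_1(x))}=O_*(\delta^2)$.
\item[(b)] The quantities $\int n_i-8\pi$, $\int n_i(x-\xi_i)$ and $\int n_i|x-\xi_i|^2$ are $O_*(\delta^2)$. The norms of $n_i-U_i$ in $L^1$ and in $H^{-1}$ are $O_*(\delta)$.
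\item[(c)] $\sum_{i<j}\B(\xi_i-\xi_j)=O_*(d+\delta^2)$, where $d^2=\|\partial_tc\|_2^2+\sum\int\chi_in|u|^2$. In particular $e^{-|\xi_i-\xi_j|}=O_*(\delta)$ and $|\xi_i-\xi_j|\ge\frac9{10}\log(1/\delta)$.
\item[(d)] Outside the cores, $0\le n-\omega\le\Lambda^C\omega\,\big(\sum e^{-|x-\xi_i|}+c'\big)$, where $c'\ge0$ and $\|c'\|_2+\|c'\|_\infty=O_*(\delta)$. Moreover $\int\omega=M-8\pi k+O_*(\delta^2)$.
\item[(e)] $8\lambda_i^2=e^{a_0}\langle g\rangle_{B_{\lambda_i}(\xi_i)}^2(1+O_*(\delta))$.
\item[(f)] With $\E_0=8\pi(\log8-1)-4\pi a_0$,
\[
\E=k\E_0+\int\omega\log\omega-64\pi^2\sum_{i<j}\B(\xi_i-\xi_j)+O_*(\delta^2).
\]
\end{description}
\end{lem}
\begin{proof}
\emph{First step: the diffuse density.} Since $c\ge0$, we have $\|\nabla g\|_2\le\delta$ and $\|g\|_2^2\le M$. Ladyzhenskaya's inequality gives $\|\omega\|_2\lesssim\delta$. The mean of $g$ on a ball of radius $1/\delta$ is $O(\delta)$. Its means on concentric balls of radii $r<r'$ differ by $O(\delta\sqrt{1+\log(r'/r)})$. With the Sobolev-Poincar\'e inequality, we get for $r\le1$
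\begin{equation}\label{gmean}
\langle\omega^2\rangle_{B_r(x)}^{1/2}\lesssim\delta^2\big(\log(2/\delta)+\log(1/r)\big).
\end{equation}

\emph{Second step: the cores.} Here $K\lesssim\sqrt\Lambda$, so Lemma \ref{bubble} applies at each point where $c\ge C_0\log(1/R)$. Each resulting bubble $(a,\lambda,\xi)$ has $\log(1/\lambda)\lesssim\Lambda$. With $r=|x-\xi|$, the weight $e^c$ equals $(\lambda^2+r^2)^{-2}$ on $B_R(\xi)$ up to a factor $\Lambda^{\pm C}$. Since $KR^{2/3}$ is small, $B_\lambda(\xi)$ has mass at least $3\pi$. By \eqref{gmean} this forces $\lambda=O_*(\delta)$.

Suppose that two bubbles have centres within $R/2$ of each other. The bound on $n-U_{\lambda,\xi}$ then shows that these centres are within $O_*(\delta)$. So we can choose a maximal family of centres $\xi_i$ at mutual distances greater than $R/2$, and $c\le C_0\log(1/R)$ outside its cores. The family has at most $M/3\pi$ members. This proves (a).

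Summing \eqref{gmean} over dyadic annuli gives $\int n_i|x-\xi_i|^2=O_*(\delta^2)$. From $n_i\le U_i+|n_i-U_i|$ and (a) we get, for $\psi\in H^1$,
\begin{equation}\label{form}
\int(n_i+U_i)\psi^2=O_*(\|\psi\|_{H^1}^2),\qquad\int n_o\psi^2=O_*(\delta^2\|\psi\|_{H^1}^2).
\end{equation}
The kernel in \eqref{virial} is $O(\Lip(X)e^{-|x-y|/2})$. Hence, by (a),
\begin{equation}\label{no}
\text{the part of the double integral in \eqref{virial} which involves }n_o\text{ is }O_*(\delta^2\Lip X).
\end{equation}

\emph{Third step: mass and profile of a core.} Let $m_i$ and $\bar x_i$ be the mass and the barycentre of $n_i$. Take $X=(x-\bar x_i)\chi_i$ in \eqref{virial}. Since $\int n|X|^2=O_*(\delta^2)$, the left-hand side is $O_*(\delta^2)$ by \eqref{form}. The interaction with another core is also $O_*(\delta^2)$, because its first order term vanishes at the barycentre. What remains is $2m_i-m_i^2/4\pi=O_*(\delta^2)$. Thus $m_i=8\pi+O_*(\delta^2)$.

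Let $g_i=\langle g\rangle_{B_{\lambda_i}(\xi_i)}$. Poincar\'e's inequality on dyadic annuli gives
\[
\int_{B_R(\xi_i)}\frac{(g-g_i)^2}{(\lambda_i^2+r^2)^2}\lesssim\int_{B_R(\xi_i)}\frac{|\nabla g|^2}{\lambda_i^2+r^2}=O_*(\delta^2).
\]
Write $g_ie^{c/2}=\theta_i\sqrt{U_i}\,e^{e/2}$, where $\theta_i=g_ie^{a_i/2}/(\sqrt8\lambda_i)$. The pointwise bound on $e$ then gives $\|\sqrt{n_i}-\theta_i\sqrt{U_i}\|_2=O_*(\delta(1+\theta_i))$. Comparing masses, we find
\begin{equation}\label{hell}
\theta_i=1+O_*(\delta),\qquad\|\sqrt{n_i}-\sqrt{U_i}\|_2=O_*(\delta).
\end{equation}
The rest of (b) follows from the Cauchy-Schwarz inequality and \eqref{form}.

\emph{Fourth step: the forces.} Put
\[
F_i=64\pi^2\sum_{j\ne i}\nabla\B(\xi_i-\xi_j).
\]
Take for $X$ a constant vector times $\chi_i$. By (b), \eqref{form} and \eqref{no}, we get $F_i=O_*(d+\delta^2)$. Group the centres into clusters by linking those at distance less than $3\Lambda$. Interactions between different clusters are $O(\delta^3)$. If $\xi_*$ is a point of a given cluster, then, with all sums taken in this cluster,
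\[
\sum_i(\xi_i-\xi_*)\cdot F_i=-64\pi^2\sum_{i<j}|\xi_i-\xi_j|\,|\nabla\B(\xi_i-\xi_j)|+O_*(\delta^3).
\]
This proves (c). Statement (d) follows from \eqref{h} and (a), with $c'=\B*n_o+|h|$.

The expansion of $\B$ shows that $\B*U_i-a_0-V_{\lambda_i,\xi_i}$ is $O_*(\lambda_i^2+r^2)$ for $r\le1$, and $O(\log(2+r))$ for $r\ge1$. By (a), (b) and (c), the function $c-\B*U_i$ is $O_*(\delta)$ in $H^1(B_1(\xi_i))$. Its mean on $B_{\lambda_i}(\xi_i)$ is therefore $O_*(\delta)$. Hence $a_i=a_0+O_*(\delta)$, and (e) follows from \eqref{hell}.

\emph{Fifth step: the energy.} In \eqref{Esplit}, the term in $h$ and the interactions involving $n_o$ are $O_*(\delta^2)$. The interaction between two cores is given by (b). From (d) and $\omega|\log\omega|\lesssim\Lambda\omega+\omega^2+\delta^2\sqrt\omega$, we get $\int n_o\log n_o=\int\omega\log\omega+O_*(\delta^2)$.

It remains to evaluate $\mathcal F(\nu)=\int\nu\log\nu-\frac12\int\nu\,\B*\nu$ at $\nu=n_i$. We have
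\[
\mathcal F(n_i)=\mathcal F(U_i)+\int n_i\log\frac{n_i}{U_i}+\int(n_i-U_i)(\log U_i-\B*U_i)-\frac12\|n_i-U_i\|_{H^{-1}}^2 .
\]
Recall that $\log U_i=\log(8\lambda_i^2)+V_{\lambda_i,\xi_i}$. By the expansion of $\B*U_i$ and (b), the last two terms are $O_*(\delta^2)$, and $\mathcal F(U_i)=\E_0+O_*(\delta^2)$. Finally,
\[
0\le n_i\log(n_i/U_i)-n_i+U_i\lesssim(\sqrt{n_i}-\sqrt{U_i})^2\big(1+\log_+(n_i/U_i)\big).
\]
On the core $n_i/U_i=O_*(\omega\lambda_i^{-2})$, so $\log_+(n_i/U_i)\lesssim C'\Lambda+e^{-C'\Lambda}\omega$ for any $C'\ge1$. Also $\int(n_i+U_i)\omega=O_*(\lambda_i^{-2})$ by \eqref{gmean}. Taking $C'$ large and using \eqref{hell}, we find $\int n_i\log(n_i/U_i)=O_*(\delta^2)$.
\end{proof}

\begin{lem}[Two balance laws]\label{laws}
Let $m=M-8\pi k$ and $\bar\chi=\sum\chi_i$. Let $L=\frac15\log(1/\delta)$ and $\varphi_i=\chi(|x-\xi_i|/L)$. Then
\begin{gather}
\int(1-\bar\chi)\,x\cdot J=2m+O_*\Big(\delta^2\big(1+\textstyle\sum|\xi_i|\big)+\delta\sqrt I\,\|\partial_tc\|_2\Big),\label{law1}\\
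\int\varphi_iJ-\e\int\partial_tc\,\nabla\B*(n\varphi_i)=F_i+O_*\big(\delta^{11/5}+\delta\|\nabla g\|_{L^2(B_{2L}(\xi_i))}\big).\label{law2}
\end{gather}
\end{lem}
\begin{proof}
For \eqref{law1}, take $X=(1-\bar\chi)x$ in \eqref{virial}. This field vanishes on the cores, so it suffices to use \eqref{form} and \eqref{no}.

For \eqref{law2}, take for $X$ a constant vector times $\varphi_i$. By \eqref{h}, the left-hand sides of \eqref{virial} and \eqref{law2} agree. By (b) and (c), the interactions between cores give $F_i+O_*(\delta^3)$. The $i$-th core interacts with $n_o$ only beyond distance $L$, and the other cores lie at distance more than $2L$ from the support of $\varphi_i$. These terms are thus $O_*(\delta^2e^{-L})=O_*(\delta^{11/5})$. The interaction of $n_o$ with itself is $O_*(\delta^4)$. Finally, (d) gives $\int n\nabla\varphi_i=-2\int\varphi_ig\nabla g+O_*(\delta^{11/5})$, and (a) bounds the last integral.
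\end{proof}

\section{Large time behaviour}\label{S6}

Fix a small $\eta>0$, and let $\Z$ be the set in Theorem \ref{apriori}. From now on $t$ is large. We call $t$ \emph{good} if $t\notin\Z$ and $D(t)\le t^{-1+\eta}$. At good times \eqref{quiet} holds with
\[
\delta^2=t^{-1+\eta},\qquad\Lambda=3t^\eta .
\]
Thus $O_*$ hides a factor $t^{C\eta}$, where $C$ does not depend on $\eta$. By Theorem \ref{apriori}, the other times occupy a fraction $o(1)$ of $[t,2t]$.

\begin{lem}\label{count}
The number $k$ of bubbles is the same at all large good times, and $m=M-8\pi k>0$.
\end{lem}
\begin{proof}
Let $\mu=\int\omega=m+O_*(\delta^2)$. Jensen's inequality gives
\[
-\mu\log(CI/\mu^2)\le\int\omega\log\omega\le\mu\log(\|\omega\|_2^2/\mu).
\]
By Lemma \ref{dec}(f), it follows that at good times
\[
-m\log t-C\log\log t\le\E\le-m(1-\eta)\log t+C .
\]
The energy is non-increasing, and we may assume $M\eta<4\pi$. So $k$ cannot increase between two good times $t<t'\le4t$. It is therefore eventually constant, and $m\ge0$.

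Suppose that $m=0$. Then $y_0=\E-k\E_0$ decreases to $0$. Lemma \ref{dec}(f) gives $y_0\le t^{-1+C\eta}$ at good times, hence at all large times. At a good time we may also apply Lemma \ref{dec} with $\delta^2=D$ and $\Lambda=2t^\eta+\log(1/D)$. The number $k$ is unchanged, since it is determined by $\int\omega$. This gives $y_0\le\Lambda^CD$. Consequently, at every large $t\notin\Z$, good or not,
\[
\frac d{dt}\log\frac1{y_0}=\frac D{y_0}\ge\Big(t^\eta+\log\fr1{y_0}\Big)^{-C}.
\]
Let $\beta=1/(C+2)$. For $\eta<\beta$ we deduce that $y_0(2t)\le\exp(-t^\beta)$. So $D\le\exp(-t^\beta)$ at some time in $[2t,3t]$. At that time \eqref{gmean} and Jensen's inequality give $\langle\log n\rangle_{B_{1/2}(0)}\le-t^\beta/2$. This contradicts Lemma \ref{logest}.
\end{proof}

\begin{prop}[Decay of the excess dissipation]\label{excess}
There is a measurable function $\X\ge t^{-2}$ such that
\begin{equation}\label{Xint}
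\int_T^{2T}\X\,dt\lesssim T^{-2/3}.
\end{equation}
It satisfies $\X\ge D$ at the times which are not good. At good times,
\begin{equation}\label{Xgood}
\|\partial_tc\|_2^2+\int\omega|u-v|^2+\sum_i\Big(\frac{|\xi_i|^2}{t^2}+\int_{B_{2L}(\xi_i)}n|u|^2\Big)=O_*(\X),
\end{equation}
and $\|\omega-mG_t\|_1=O_*(t^{-1/4})$.
\end{prop}
\begin{proof}
Put $y=\mathcal L-k\E_0-m\log(m/4\pi t)$, so that $|y|\lesssim\log t$. At a good time let $\mu=\int\omega$ and
\[
\mathcal H=\int\omega\log\frac\omega{\mu G_t}+\frac{2\pi}t\sum|\xi_i|^2 .
\]

\emph{First step: comparison of $y$ and $\mathcal H$.} We claim that
\begin{equation}\label{yH}
\mathcal H-O_*(d+\delta^2)\le y\le(1+O_*(\delta))\mathcal H+O_*(\delta^2).
\end{equation}
We use Lemma \ref{dec}(b),(c),(d),(f) and $|\xi_i|^2\lesssim t\log t$. The only term not covered directly is $t^{-1}\int|x|^2\omega c'$. For this term, apply the entropy inequality
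\[
\int\omega\psi\le\int\omega\log\frac\omega{\mu G_t}+\mu\log\int G_te^\psi\qquad\text{with }\psi=\frac{|x|^2c'}{8t\|c'\|_\infty}.
\]
Since $\int G_t(e^\psi-1)\lesssim t^{-1/2}\|c'\|_2/\|c'\|_\infty$, the term is $O_*(\delta\mathcal H+\delta^2)$. This proves \eqref{yH}.

\emph{Second step: the differential inequality.} By \eqref{Lprime} and \eqref{law1}, at good times
\[
y'=-\Y+t^{-1}O_*\Big(\delta^2\big(1+\textstyle\sum|\xi_i|\big)+\delta\sqrt I\,\|\partial_tc\|_2\Big),
\]
where
\[
\Y=\e\|\partial_tc\|_2^2+\int nQ,\qquad Q=\bar\chi\,(|u|^2-u\cdot v+|v|^2)+(1-\bar\chi)|u-v|^2 .
\]
The form $Q$ is at least each of $\frac34|u-v|^2$, $\frac34\bar\chi|v|^2$ and $\frac12\bar\chi|u|^2$. With Lemma \ref{dec}(a), this bounds the left-hand side of \eqref{Xgood} by $O_*(\Y+t^{-2})$. It also gives $|\xi_i|^2/t^2\lesssim\Y+t^{-2}$. By Young's inequality, we conclude that $y'\le-0.99\,\Y+O_*(t^{-2})$.

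The Gaussian logarithmic Sobolev inequality \cite{Gr} reads $\int\omega\log(\omega/\mu G_t)\le t\int\omega|u-v|^2$. Splitting $n=\omega+(n-\omega)$, we get
\[
\Y\ge\frac34\int\omega|u-v|^2+\frac34\int(n-\omega)\bar\chi|v|^2\ge\frac{3\mathcal H}{4t}-O_*(t^{-2}).
\]
Define $\X=t^{-2+C_1\eta}-y'$ at good times, with $C_1$ large, and $\X=D+t^{-2}$ at the other times. At good times, $\X\ge0.99\,\Y+t^{-2}$, and $\X\ge0.74\,y_+/t$ by \eqref{yH}. At the other times, $y'\le-D/2+m/t$, and $D>t^{-1+\eta}$ unless $t\in\Z$. In all cases,
\begin{equation}\label{ode}
y'\le-\frac{2y_+}{3t}-\frac\X{20}+t^{-2+C_1\eta}+C\mathbf 1_\Z .
\end{equation}

\emph{Third step: integration.} By \eqref{ode} and Theorem \ref{apriori}(ii), $y_+\lesssim t^{-2/3}$. Let $P(T)=\int_T^{2T}\X$. Then $P(T)\lesssim\log T$, again by \eqref{ode}. Choose a good time $t'\in[2T,4T]$ with $\X(t')\lesssim P(2T)/T$. By \eqref{yH} and \eqref{Xgood}, $y(t')\ge-O_*(\sqrt{\X(t')})$. Integrating \eqref{ode} over $[T,t']$ gives
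\[
P(T)\lesssim T^{-2/3}+T^{C\eta}\sqrt{P(2T)/T}.
\]
Two iterations of this inequality yield \eqref{Xint}. Finally $d\lesssim\delta$, so \eqref{yH} gives $\mathcal H=O_*(t^{-1/2})$. The last assertion follows from the Csisz\'ar-Kullback inequality.
\end{proof}

We now pass from good times to all times. By \eqref{Xint}, the times in $[t/2,t]$ which are not good have measure $O(t^{1/3})$, and the integral of $\sqrt D$ over them is $O(t^{-1/6})$. So every large $t$ is preceded by a good time $t'$ such that
\begin{equation}\label{gap}
t-t'\lesssim t^{1/3},\qquad\int_{t'}^t\sqrt D\lesssim t^{-1/6},\qquad\int_{t'}^t\ell\lesssim t^{1/3+\eta}.
\end{equation}

\begin{lem}\label{alltimes}
At all large times, $\int(mG_t-n)_+\lesssim t^{-1/8+C\eta}$. There are absolutely continuous curves $z_1,\dots,z_k$, at mutual distances at least $\frac13\log t$, such that
\begin{equation}\label{lump}
\int_{B_r(z_i)}n=8\pi+O(t^{-1/6}/r)\qquad(t^{-1/12}\le r\le2).
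\end{equation}
They satisfy $|z_i'|\lesssim\sqrt D$ and $|z_i'|\le t^{C\eta}\sqrt\X$. At good times, after relabelling the $\xi_i$,
\begin{equation}\label{zgood}
z_i=\xi_i+O_*(\delta^2),\qquad\int\varphi_iJ=8\pi z_i'+O_*(\delta\sqrt\X).
\end{equation}
\end{lem}
\begin{proof}
Let $\bar n=mG_t$, $p=n/\bar n$ and $\psi(p)=(1-p)_+^2$. Since $\bar n$ solves the heat equation,
\[
\frac d{dt}\int\bar n\psi(p)=\int\bar n\psi''(p)\big(p\nabla p\cdot\nabla c-|\nabla p|^2\big)\lesssim\ell/t .
\]
At the time $t'$ of \eqref{gap}, $\int\bar n\psi(p)\le\|\bar n-\omega\|_1$, because $n\ge\omega$. Hence $\int\bar n\psi(p)\lesssim t^{-1/4+C\eta}$ at time $t$. The first assertion follows by the Cauchy-Schwarz inequality.

By \eqref{transport}, \eqref{gap} and Lemma \ref{dec}, the estimate \eqref{lump} holds with $\xi_i(t')$ in place of $z_i$. Moreover, the rest of $n(t)$ has mass $o(1)$ in every unit ball. Near each $\xi_i(t')$, the equation
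\[
\int n(x,t)\,(x-z)\,\chi(|x-z|)\,dx=0
\]
has Jacobian $-(8\pi+o(1))\mathrm{Id}$ with respect to $z$. So it has a unique solution $z_i=\xi_i(t')+O(t^{-1/6})$ there. These $k$ solutions depend continuously on $t$. Differentiation gives
\[
\Big(\int n\,\nabla\big[(x-z_i)\chi\big]\Big)z_i'=\int J\cdot\nabla\big[(x-z_i)\chi\big].
\]
The remaining assertions follow from this formula, Lemma \ref{dec}(a),(b) and \eqref{Xgood}.
\end{proof}

\section{At most one aggregate}\label{S7}

Let $\mathcal S$ consist of the times which are not good, together with those at which $\X>t^{-7/6}$. By \eqref{Xint} and Theorem \ref{apriori},
\begin{equation}\label{Sset}
|\mathcal S\cap[T,2T]|\lesssim T^{1/2},\qquad\int_{\mathcal S\cap[T,2T]}\sqrt{\X\ell}\,dt\lesssim T^{-1/12+\eta}.
\end{equation}
Put $\bar\lambda^2=e^{a_0}m/(32\pi t)=e^{-4\gamma}m/(2\pi t)$.

\begin{lem}[Size of the bubbles]\label{size}
For $t\notin\mathcal S$, $\lambda_i=\bar\lambda\,(1+O_*(\sqrt{t\X}))$.
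\end{lem}
\begin{proof}
Let $p=g/\sqrt{mG_t}$. By \eqref{Xgood}, $\int G_t|\nabla p|^2=O_*(\X)$ and $|\xi_i|^2/t=O_*(t\X)=o(1)$. Also $\int G_tp^2=1+O_*(\delta^2)$. The Gaussian Poincar\'e inequality then gives $\int G_t(p-1)^2=O_*(t\X)$.

On $B_{\sqrt t}(\xi_i)$, the weight $G_t$ is comparable to $1/t$. Comparing the means of $p$ on concentric balls, we get $\langle p\rangle_{B_{\lambda_i}(\xi_i)}=1+O_*(\sqrt{t\X})$. On this small ball, $G_t=(4\pi t)^{-1}(1+O_*(t\X))$. Since $\delta=O_*(\sqrt{t\X})$, Lemma \ref{dec}(e) concludes the proof.
\end{proof}

\begin{prop}\label{one}
We have $k\le1$. If $k=1$, there is a point $\xi_\infty$ such that $|z_1(t)-\xi_\infty|\lesssim t^{-1/12+C\eta}$.
\end{prop}
\begin{proof}
Define
\[
W_i=\B*U_{\bar\lambda,z_i},\qquad\tilde c=c-\sum W_j,\qquad\sigma_i=\e\int\tilde c\,\nabla W_i,\qquad\Gamma=8\pi+\frac\e2\|\nabla W_i\|_2^2 .
\]
The friction coefficient $\Gamma$ depends only on $t$, and not on $i$. It satisfies $8\pi\le\Gamma\lesssim\log t$ and $|\Gamma'|\lesssim1/t$. We also have $\|\partial_tW_i\|_2\lesssim|z_i'|\sqrt{\log t}+t^{-3/2}$. At good times $\|\tilde c\|_2=O_*(\delta)$, by Lemma \ref{dec}. So \eqref{gap} gives $|\sigma_i|\lesssim t^{-1/6+C\eta}$ at all times.

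Since $W_i$ is radial about $z_i$, we have $\int\partial_tW_i\nabla W_i=-\frac12\|\nabla W_i\|_2^2\,z_i'$. Therefore
\begin{equation}\label{sigma}
\Gamma z_i'-\sigma_i'=8\pi z_i'-\e\int\partial_tc\,\nabla W_i+\e\int\nabla\tilde c\;\partial_tW_i+\e\sum_{j\ne i}\int\partial_tW_j\nabla W_i .
\end{equation}
At all times the right-hand side is $O(t^{C\eta}\sqrt{\X\ell})$.

Now let $t\notin\mathcal S$. In both $L^1$ and $H^{-1}$,
\begin{equation}\label{UU}
\|U_i-U_{\bar\lambda,z_i}\|\lesssim\frac{|\lambda_i-\bar\lambda|+|\xi_i-z_i|}{\bar\lambda}=O_*(\sqrt{t\X}),
\end{equation}
by Lemma \ref{size} and \eqref{zgood}. With Lemma \ref{dec}(a),(b) and \eqref{h}, this gives
\[
\|\nabla\tilde c\|_2+\|\nabla\B*(n\varphi_i)-\nabla W_i\|_2=O_*(\sqrt{t\X}).
\]
We have $\|\nabla W_i\|_1\lesssim1$. By Lemma \ref{dec}(c), $|\nabla W_i|=O_*(\delta^{1/2})$ at distance at least $|z_i-z_j|/2$ from $z_i$. So the last sum in \eqref{sigma} is $O_*(\delta^{1/2}\sqrt\X)$. Inserting \eqref{law2} and \eqref{zgood} into \eqref{sigma}, we obtain
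\[
\Gamma z_i'-\sigma_i'=64\pi^2\sum_{j\ne i}\nabla\B(z_i-z_j)+O_*\big(\delta^{11/5}+\sqrt t\,\X+\delta^{1/2}\sqrt\X\big).
\]
By \eqref{Xint}, the integrals over $[T,2T]$ of the three error terms are of order $T^{-1/10}$, $T^{-1/6}$ and $T^{-1/12}$, up to a factor $T^{C\eta}$. On $\mathcal S$ we use \eqref{Sset} instead. The corrected centres $p_i=z_i-\sigma_i/\Gamma$ thus satisfy
\begin{equation}\label{motion}
p_i'=\frac{64\pi^2}\Gamma\,\mathbf 1_{t\notin\mathcal S}\sum_{j\ne i}\nabla\B(z_i-z_j)+b_i,\qquad\int_T^\infty|b_i|\,dt\lesssim T^{-1/12+C\eta}.
\end{equation}

For $k=1$ this gives the convergence of $z_1$. Suppose that $k\ge2$. Since $p_i-z_i\to0$ and $\B$ is radially decreasing, $(p_i-p_j)\cdot\nabla\B(z_i-z_j)\le0$. Hence \eqref{motion} yields
\[
\frac d{dt}\Big(\sum_{i<j}|p_i-p_j|^2\Big)^{1/2}\lesssim\sum|b_i| .
\]
The mutual distances therefore stay bounded. This contradicts $|z_i-z_j|\ge\frac13\log t$.
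\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{profile}]
Take $\eta$ small. If $k=1$, then $m=M-8\pi>0$ by Lemma \ref{count}. Proposition \ref{one} and \eqref{lump} give the mass of the ball in (ii). Outside this ball,
\[
\int|n-mG_t|\le\Big|\int(n-mG_t)\Big|+2\int(mG_t-n)_+ .
\]
Mass conservation and Lemma \ref{alltimes} then give (ii). Theorem \ref{profile} follows from Lemma \ref{dec}(b),(d), Proposition \ref{excess}, \eqref{UU} and \eqref{Sset}, after undoing the scaling of $\alpha$.

If $k=0$, Lemma \ref{alltimes} gives the $L^1$ estimate in (i). At good times, $\|n\|_2+\|\nabla c\|_4=O_*(\delta)$ by Lemma \ref{dec}(a) and \eqref{h}. On the interval $[t',t]$ of \eqref{gap}, Duhamel's formula gives
\[
\sup\|\nabla c\|_4\lesssim\|\nabla c(t')\|_4+\sup\|n\|_2,\qquad\sup\|n\|_2\le\|n(t')\|_2+C(t-t')^{1/4}\sup\|n\|_2\sup\|\nabla c\|_4 .
\]
By a continuity argument, $\|n\|_2+\|\nabla c\|_4\lesssim t^{-1/2+C\eta}$ at all large times. Parabolic smoothing with a drift bounded in $L^4$ then gives $\|n(t)\|_\infty\lesssim\|n(t-1)\|_2\to0$.
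\end{proof}

\section{Appendix}

\subsection{The bubble lemma}\label{A1}

\begin{proof}[Proof of Lemma \ref{bubble}]
\emph{First step: an almost holomorphic quantity.} In complex notation, let $Q=c_{zz}-\frac12c_z^2\in L^2$. From $\Delta c=f-n$ we get
\[
4\partial_{\bar z}Q=f_z-fc_z-(n_z-nc_z).
\]
So $Q$ is the sum of a multiple of the Beurling transform of $f$ and the Cauchy transform of an $L^1$ function. There is no entire part, because all these terms have means tending to zero on large balls. The $L^1$ function has norm $O(\|f\|_2\|\nabla c\|_2+\sqrt{MD})$. With $p=25/13$, it follows that $\|Q\|_{L^p(B_r)}\lesssim Kr^{1/25}$ on every ball.

The function $w=e^{-c/2}\le1$ satisfies $w_{zz}=-\frac12Qw$. Let $\mathcal P=\operatorname{span}\{1,x_1,x_2,|x|^2\}$. For balls $B_r$ with a given centre, let $w^*(r)=\max_{\bar B_r}w$ and
\[
\tn\psi_r=\|\psi\|_{L^\infty(B_r)}+r^{24/25}\big(\|\nabla\psi\|_{L^{50}(B_r)}+\|\nabla^2\psi\|_{L^p(B_r)}\big).
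\]
The trace-free Hessian $S$ of $w$ has size comparable to $|w_{zz}|$, and $\nabla\Delta w=2\,\nabla\cdot S$. Ne\v cas' inequality $\|\psi-\langle\psi\rangle_B\|_{L^p(B)}\lesssim\|\nabla\psi\|_{W^{-1,p}(B)}$ \cite{Ne} therefore controls $\Delta w$ up to a constant. By the Poincar\'e and Sobolev inequalities, there is $P_r\in\mathcal P$ such that
\begin{equation}\label{korn}
\tn{w-P_r}_r\le CKr\,w^*(r).
\end{equation}

\emph{Second step: the smallest scale.} By \eqref{duh}, the maximum of $w$ on any ball of radius $R$ is at least $R^{C_1}$. Let $s=\theta R^{C_1}$, with $\theta$ small, and choose $C_0$ so that $w(y)\le s$. Since $w\to1$ at infinity, the connected component $\Omega$ of $\{w\le2s\}$ containing $y$ is compact.

Let $x_0$ minimize $w$ on $\Omega$, and centre the balls at $x_0$. Let $r_0\le R$ be the smallest radius with $w^*(r_0)=2w(x_0)$. Then $\bar B_{r_0}\subset\Omega$, so $x_0$ minimizes $w$ on this ball. The only element of $\mathcal P$ whose minimum on the unit disc is $1$, attained at the centre, and whose maximum is $2$, is $1+|x|^2$. By \eqref{korn} and compactness, for small $\kappa$ we therefore have
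\[
P:=P_{r_0}=b\,(\lambda^2+|x-\xi|^2),
\]
where $\lambda/r_0$ and $br_0^2/w(x_0)$ lie in $[0.9,1.1]$, and $|\xi-x_0|\le r_0/10$.

\emph{Third step: larger scales.} Let $r_j=2^jr_0\le4R$. We claim that
\begin{equation}\label{ind}
\tn{w-P}_{r_j}\le C_2Kb\,r_j^3 .
\end{equation}
This holds for $j=0$. Suppose it holds up to the index $j$. For small $\kappa$, we then have $w^*(r_i)\le4br_i^2$ for $i\le j$. Elements of $\mathcal P$ satisfy $\tn\cdot_r\le C(r/r')^2\tn\cdot_{r'}$ for $r\ge r'$. Applying this to $P_{r_{j+1}}$ and using \eqref{korn}, we get $w^*(r_{j+1})\le Cw^*(r_j)$. Hence $\tn{P_{r_{i+1}}-P_{r_i}}_{r_i}\le CKbr_i^3$ for $i\le j$, and
\[
\tn{w-P}_{r_{j+1}}\le CKb\sum_{i\le j+1}r_i^3(r_{j+1}/r_i)^2\le CKb\,r_{j+1}^3 .
\]
The last constant does not depend on $C_2$. This proves \eqref{ind}.

Put $a=-2\log b$ and $e=-2\log(w/P)$. On $A_j=B_{r_j}\setminus B_{r_{j-1}}$, and on $A_0=B_{r_0}$, the polynomial $P$ is comparable to $br_j^2$. So \eqref{ind} gives
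\[
\|e\|_{L^\infty(A_j)}\lesssim Kr_j,\qquad\|\nabla e\|_{L^{50}(A_j)}+\|\nabla^2e\|_{L^p(A_j)}\lesssim Kr_j^{1/25}.
\]
Summing over $j$ and using $n-U_{\lambda,\xi}=f-\Delta e$, we get the bounds on $e$ and on $n$. We also get $\|\nabla e\|_{L^2(B_R(\xi))}\lesssim KR\le1$, and hence $\log(R/\lambda)\lesssim\ell$.

Finally, $bR^2$ is comparable to $w^*(R)\in[s/\theta,1]$, which gives the bounds on $a$. For small $\theta$, it also shows that $\lambda\lesssim\sqrt\theta R$ and that $w>2s$ on $\partial B_{R/8}(\xi)$. Therefore $y\in\Omega\subset B_{R/8}(\xi)$.
\end{proof}

\subsection{The positivity lemmas}\label{A2}

\begin{proof}[Proof of Lemma \ref{logest}]
Let $r(t)^2=\min\{t,\max(t_1-t,4r_0^2)\}$. Let $y(t)$ move linearly from $0$ to $x_0$ during $[1,\frac{1+t_1}2]$, and stay at $x_0$ afterwards. Put
\[
\psi=(1-|x-y|^2/r^2)_+,\qquad\varphi=\frac{3\psi^2}{\pi r^2},\qquad b=(-\log n-\beta(t))_+ .
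\]
Here $\int\varphi=1$, and $\beta$ is an increasing function with $\beta(1)=0$, to be chosen. Since $\Delta c\le f$, Kato's inequality gives
\[
\partial_tb\le\Delta b-|\nabla b|^2-\nabla\cdot(b\nabla c)+(b+1)|f|-\beta'\mathbf 1_{b>0}.
\]
Let $\bar b=\int\varphi b$, $\Theta^2=\int\varphi|\nabla b|^2$ and $\nu=\int_{b>0}\varphi$. On the unit disc, the weighted Poincar\'e inequality \cite{BS} bounds the $L^2$ oscillation of a function by the $L^2$ norm of its gradient times the distance to the boundary. With Sobolev's inequality it gives, for $2\le q<\infty$,
\[
\langle|b-\bar b|^2\rangle_{B_r(y)}^{1/2}\lesssim r\Theta,\qquad\langle(\psi b)^q\rangle_{B_r(y)}^{1/q}\lesssim\bar b+r\Theta .
\]
We test the inequality for $b$ against $\varphi$. The term containing $\nabla c$ is estimated with $q=4$ and \eqref{duh}. The term containing $c$ is estimated with $q=\max(2,4/\eta)$. With $\Omega=t_1^{\eta/2}r^{-2}+|r'|^2+|y'|^2+D$, we obtain
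\[
\bar b'\le-\Theta^2+C\frac{\sqrt\Omega}r(1+\bar b+r\Theta)-\nu\beta' .
\]
If $\nu\le1/2$, then $\bar b\lesssim r\Theta$, and so $\bar b'\le C_1\Omega$. If $\nu>1/2$, then $\bar b'\le C_1\Omega(1+\bar b)-\beta'/2$. Set $b^*=1+\bar b(1)+C_1\int_1^{t_1}\Omega$ and $\beta'=2C_1b^*\Omega$. By continuity, $\bar b\le b^*$ on $[1,t_1]$. Hence
\[
\int\varphi\,(\log n)_-\le\bar b+\beta\lesssim\Big(1+\int_1^{t_1}\Omega\Big)^2 .
\]
To conclude, note that $\int_1^{t_1}\Omega\lesssim t_1^{\eta/2}(\N(t_1)+\log(1/r_0))+|x_0|^2/t_1$. Note also that $r=2r_0$ and $y=x_0$ for $t\ge t_1-r_0^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{DG}]
The hypotheses and the bound on $\nabla c$ in \eqref{duh} are scale invariant, so we take $r=1$. Let $b_j=(1-2^jn/\delta)_+$. Let $\varphi_j$ be cutoffs which vanish near the parabolic boundary of $Q$ and equal $1$ on the half cylinder. We choose them so that $\varphi_{j-1}=1$ on the support of $\varphi_j$, and $|\nabla\varphi_j|^2+|\partial_t\varphi_j|\lesssim4^j$. Put
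\[
Y_j=\sup_t\int b_j^2\varphi_j^2+\iint|\nabla(b_j\varphi_j)|^2,\qquad E_j=\{b_j\varphi_j>0\}.
\]
Test the equation against $b_j\varphi_j^2$. After an integration by parts, $\Delta c$ appears with the coefficient $(b_j-b_j^2/2)\varphi_j^2\ge0$, so it may be replaced by $|f|$. Hence
\[
Y_j\lesssim4^j|E_j|+2^j\int|E_j(t)|^{1/4}dt+\theta^{1/2}|E_j|^{1/2}.
\]
In particular $Y_0\lesssim\theta^{1/4}$. On $E_j$ we have $b_{j-1}\varphi_{j-1}\ge1/2$. The Gagliardo-Nirenberg inequalities in $L^4$ and $L^{10}$ then give $|E_j|\lesssim Y_{j-1}^2$ and $\int|E_j(t)|^{1/4}dt\lesssim Y_{j-1}^{5/4}$. As long as $Y_{j-1}\le1$, it follows that
\[
Y_j\le C\big(4^jY_{j-1}^{1/4}+\theta^{1/2}\big)Y_{j-1}.
\]
For $N\ge8$ and small $\theta$, induction gives $Y_j\le2^{-Nj}Y_0$. Finally, $|\{x\in B_{1/2}:n(x,t_1)<2^{-j-1}\delta\}|\le4Y_j$.
\end{proof}

\end{document}
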